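\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\LL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Monotone Paths in Line and Pseudoline Arrangements:\\ A Subquadratic Bound and a Quadratic Construction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the largest number of turns that an $x$-monotone path can make in an arrangement, in two settings. For $n$ straight lines, there are paths with $n^{2-o(1)}$ turns, and the trivial quadratic upper bound had been improved only by a constant factor. We prove that the number of turns is $o(n^2)$. The proof splits the rank of a point in the arrangement into parts that change monotonically along lines, and studies these parts in a limit of arrangements. For $n$ pseudolines, we construct paths with $\Omega(n^2)$ turns. This is optimal, and improves Matou\v sek's bound $\Omega(n^2/\log n)$ from 1991. The two problems therefore have different orders of growth.

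\medskip\noindent\textbf{Keywords:} line arrangement, pseudoline arrangement, monotone path, rank potential, ergodic theorem
\end{abstract}

\section{Introduction}

Let $\LL$ be a set of $n$ curves in the plane, each the graph of a continuous function on $\R$. A \emph{monotone path} in $\LL$ travels from left to right along these curves, and may switch from one curve to another where the two cross. Each switch is a \emph{turn}. If every two curves cross at most once, a path makes at most $\binom n2$ turns. We ask whether it can make a constant fraction of this number, and we answer the question both for lines and for pseudolines.

\subsection{The problem for lines}
When $\LL$ consists of non-vertical lines, a monotone path with $k$ turns is a sequence $\ell_0,\ldots,\ell_k$ of lines of $\LL$, repetitions allowed, in which consecutive lines cross and
\begin{equation}\label{eq:path}
x(\ell_0\cap\ell_1)<x(\ell_1\cap\ell_2)<\cdots<x(\ell_{k-1}\cap\ell_k).
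\end{equation}
Here $x(p)$ is the abscissa of the point $p$. We write $\lambda(n)$ for the largest possible $k$ over all sets of $n$ lines. By point-line duality, $\lambda(n)$ is also the largest number of edges in a polygonal walk on $n$ points whose edges have strictly increasing slopes.

\subsection{The problem for pseudolines}
An \emph{arrangement of pseudolines} is a set of graphs of continuous functions, every two of which meet exactly once and cross there. We write $\lambda^*(n)$ for the largest number of turns of a monotone path in an arrangement of $n$ pseudolines. Then $\lambda(n)\le\lambda^*(n)\le\binom n2$.

\subsection{Background}
The problem goes back to the work of Edelsbrunner and Guibas on sweeping arrangements~\cite{EG}; see also~\cite{BMP}. Sharir observed that $\lambda(n)=\Omega(n^{3/2})$. The exponent was raised to $5/3$ by Matou\v sek~\cite{Mat} and to $7/4$ by Radoi\v ci\'c and T\'oth~\cite{RT}. Balogh, Regev, Smyth, Steiger and Szegedy~\cite{BRSSS} then proved that
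\[
\lambda(n)=\Omega\bigl(n^2/C^{\sqrt{\log n}}\bigr)
\]
for a constant $C>1$. In the other direction, only the constant in the trivial bound has been improved~\cite{RT}. Dumitrescu~\cite{Dum} obtained subquadratic bounds when the lines have a bounded number of directions. To our knowledge, it has remained open whether $\lambda(n)=o(n^2)$.

For pseudolines, Matou\v sek~\cite{Mat} showed that $\lambda^*(n)=\Omega(n^2/\log n)$. We know of no better lower bound.

Monotone paths also appear in the work of Ben-Avraham et al.~\cite{BHJKRST} on matching point sets under translation. They bound the number of changes of an optimal matching by means of a potential due to Rote~\cite{Rote}, a sum of ranks. In the dual arrangement, the rank of a point is the number of lines below it, and their argument succeeds because the potential is monotone apart from a controlled number of drops. They cite~\cite{BRSSS} as an obstacle to sharpening that argument, and do not study upper bounds for the paths themselves.

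\subsection{Our results}
For lines we prove (Theorem~\ref{thm:lines}) that
\[
\lambda(n)=o(n^2).
\]
By~\cite{BRSSS}, the exponent $2$ cannot be lowered. Our proof uses a limit argument and gives no explicit rate, so the exact order of $\lambda(n)$ remains undetermined.

The proof uses counts that resemble the rank potential of~\cite{BHJKRST,Rote}. We divide the lines into nine classes by slope, and count separately the lines of each class that lie below a point. Each of these nine ranks is monotone along every line of another class, so there are no drops to pay for.

The argument runs as follows. A path with quadratically many turns must return quickly to the lines that it uses (Section~\ref{properties}). Along a typical such line $b$, the ranks change at steady rates, and comparing rates produces lines that run almost parallel to $b$ at any prescribed large distance. The vertical gap between two lines is an affine function, and this forces the vertices on $b$ to be fairly evenly spaced: the width spanned by $M$ consecutive vertices grows no faster than $M^{3/2}$. But the vertical slab spanned by these vertices contains $\Omega(M^2)$ vertices of the arrangement, so its width must typically grow quadratically (Section~\ref{upper}).

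For pseudolines we prove (Theorem~\ref{thm:pseudo}) that
\[
\lambda^*(n)=\Theta(n^2).
\]
As in the earlier constructions~\cite{BRSSS,Mat,RT}, we place short paths in small clusters and link them by bundles of steeper curves. The new point is that the number of curves added in a round decreases geometrically from round to round. The theorem also shows that no argument valid for pseudolines can give a subquadratic bound for lines.

\section{Properties of long monotone paths}\label{properties}

In this section and the next we assume, for a contradiction, that there is an $\varepsilon>0$ and a sequence of arrangements of $n\to\infty$ lines, each with a monotone path that makes at least $\varepsilon n^2$ turns. The inequalities~\eqref{eq:path} survive small perturbations. We may therefore assume that no two lines are parallel, no three are concurrent, and the vertices have distinct abscissae $x_1<x_2<\cdots$. The words \emph{steeper} and \emph{shallower} refer to larger and smaller slope, with sign.

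\begin{lemma}\label{lem:triangle}
If $a,b,c$ have increasing slopes, then $x(a\cap c)$ lies between $x(a\cap b)$ and $x(b\cap c)$.
\end{lemma}
\begin{proof}
The functions $c-b$ and $b-a$ are increasing, so their sum $c-a$ vanishes between their zeros.
\end{proof}

\paragraph{Flags.} A \emph{flag} is a pair $(v,\ell)$ of a vertex and one of the two lines through it. We use three permutations of the $n(n-1)$ flags.
\begin{itemize}
\item $\sigma$ keeps the vertex and switches to the other line.
\item $S$ keeps the line and moves to the next vertex on it, to the right.
\item $T$ moves to the next vertex in the order $x_1<x_2<\cdots$. It takes the steeper line there if and only if $\ell$ is the steeper line at $v$.
\end{itemize}
To make $S$ and $T$ permutations, we let them wrap around from the last vertex to the first.

\paragraph{The limit.} Take the ultraproduct of our arrangements along a non-principal ultrafilter. It is an arrangement of lines, with a monotone path, over the ordered field of hyperreal numbers. First-order statements true in all the finite arrangements hold in it as well. Let $\Omega$ be its set of flags. A subset of $\Omega$ is \emph{internal} if it is an ultraproduct of sets of flags.

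We use Loeb's theorem~\cite{Loeb} (see also~\cite{ES}): there is a probability measure $\mu$, on the $\sigma$-algebra generated by the internal sets, which assigns to each internal set the limit of its densities along the ultrafilter. The maps $\sigma,S,T$ preserve $\mu$. The flags at turns form a set of measure at least $2\varepsilon$. Below, ``finite'' and ``integer'' have their ordinary, standard meaning.

The only other tool we need is Birkhoff's ergodic theorem, in the following form~\cite{Wal}.

\begin{theorem}[Birkhoff]\label{thm:birkhoff}
Let $U$ be an invertible measure-preserving map of a probability space, and let $E$ be a measurable set. For almost every $\omega$, the two limits
\[
\lim_{k\to\infty}\frac1k\,\bigl|\{1\le i\le k: U^{\pm i}\omega\in E\}\bigr|
\]
exist and are equal. Their common value, the \emph{frequency} of $E$, is positive if $U^i\omega\in E$ for some $i\in\Z$.
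\end{theorem}

We apply this theorem to $U\in\{S,T,\sigma S\sigma\}$ and to a countable family of sets $E$. Each of these sets is described below, using only integer and rational parameters, as a countable Boolean combination of internal sets. Discard all flags at which one of these applications fails.

Discard also the flags at which $S$ or $T$ wraps around; they form a null set. Next, give each line a \emph{label} in $[0,1]$, namely the limit of its position in the slope order divided by $n$. Discard the flags whose two lines have the same label. They too form a null set, since for every $\delta>0$ at most $\delta n^2$ pairs of lines are within $\delta n$ positions of each other.

Finally, discard the images of all discarded flags under the countable group generated by $\sigma,S,T$. The remaining flags are \emph{generic}. They have full measure, and are closed under $\sigma,S,T$ and their inverses.

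\paragraph{Epochs.} The \emph{epoch} of a flag $\omega$ is the set of vertices of the flags $T^i\omega$, $i\in\Z$. We use the same word for the range of abscissae that these vertices span. Only finitely many vertices lie between two abscissae of one epoch.

Fix a generic flag at a turn, and consider its epoch. All flags in this epoch are generic. By Theorem~\ref{thm:birkhoff} for $T$, the epoch contains infinitely many turns in both directions. They cut the path into \emph{runs}, each lying on a single line. A line that carries one of these runs is a \emph{path line}.

\begin{lemma}\label{lem:return}
Every path line has infinitely many turns in the epoch, both to the left and to the right.
\end{lemma}
\begin{proof}
By symmetry it suffices to show that no path line has a last turn in the epoch. Let $G$ be the set of flags $(v,\ell)$ such that $v$ is the last turn on $\ell$ in the epoch of $v$. Call a line \emph{brief} if it belongs to a flag of $G$ in our epoch, and suppose that a brief line exists.

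\emph{A brief line has finitely many vertices in the epoch.} Let $\omega=(v,\ell)\in G$. If $\ell$ had infinitely many vertices in the epoch, then $S^i\omega$ would stay in the epoch for all $i\ge0$, or for all $i\le 0$. By Theorem~\ref{thm:birkhoff}, one of these flags with $i\neq0$ would lie in $G$. This is impossible, since $\ell$ has only one last turn.

Consequently, within the epoch, a brief line lies strictly on one side of the path before its first vertex, and strictly on one side after its last vertex. We say that it \emph{starts} and \emph{ends} on these sides.

\emph{All brief lines end on the same side.} Let $G_L$ consist of those $(v,\ell)\in G$ for which all vertices of $\ell$ in the epoch are within $L$ places of $v$ in the order by abscissa. Our epoch meets $G_L$ for some $L$, so it meets $G_L$ infinitely often to the right. Hence, given two brief lines, there is a brief line $\ell'$ whose vertices in the epoch all come after theirs.

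Let $\ell$ be either of the two given lines. It does not cross $\ell'$ in the epoch. If $\ell'$ is above $\ell$ there, then looking at a turn on $\ell$ shows that $\ell'$ starts above the path, and looking at a turn on $\ell'$ shows that $\ell$ ends below it. If $\ell'$ is below $\ell$, both conclusions are reversed. So the side on which $\ell$ ends is determined by $\ell'$, which proves the claim. After a reflection in the $x$-axis, we may assume that all brief lines end below the path.

Now let $\ell$ be brief, let $\xi$ be the abscissa of its last turn, and let $e_1,e_2,\ldots$ be the lines of the successive runs to the right of $\xi$.

Suppose that some $e_i$ is a steepest one. When the path leaves $e_i$, it goes below it. It then follows only shallower lines, so it never meets $e_i$ again in the epoch. Thus $e_i$ is brief and ends above the path, a contradiction.

Otherwise there are infinitely many $i\ge 2$ for which $e_i$ is steeper than all of $e_1,\ldots,e_{i-1}$. Such a line is below the path at $\xi$, and hence below $\ell$. At the start of its run it is on the path, and hence above $\ell$ once $i$ is large. So infinitely many distinct lines cross $\ell$ in the epoch, again a contradiction.
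\end{proof}

In particular, if $\omega$ is a flag on a path line in the epoch, then all the flags $S^i\omega$, $i\in\Z$, stay in the epoch.

\begin{lemma}\label{lem:chain}
For every path line $b$ there are path lines $\ell_{-4},\ldots,\ell_4$ with strictly increasing labels, with $\ell_0=b$, every two of which cross in the epoch.
\end{lemma}
\begin{proof}
Let $\ell$ be a path line. After a run on $\ell$, the path meets $\ell$ again, by Lemma~\ref{lem:return}. If it leaves on a steeper line, then it is above $\ell$ until it first returns, so it returns on a shallower line. If it leaves on a shallower line, it returns on a steeper one. In both cases $\ell$ is crossed in the epoch by a steeper path line and by a shallower path line.

Starting from $b$, apply this four times in each direction. Consecutive lines cross at a generic flag, so their labels differ. Lemma~\ref{lem:triangle} and induction show that every two of the nine lines cross in the epoch.
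\end{proof}

\noindent\emph{Remark.} Everything so far holds for pseudolines as well, with the order of the curves at the far right in place of the order by slope.

\section{A subquadratic bound for lines}\label{upper}

We keep a generic flag $\omega=(v,b)$ at a turn, and the lines $\ell_{-4},\ldots,\ell_4$ of Lemma~\ref{lem:chain}. Choose eight rational numbers that strictly separate their labels. Cutting the slope order at the corresponding fractions of $n$ divides all the lines into nine internal classes $\LL_{-4},\ldots,\LL_4$, in order of increasing slope, with $\ell_j\in\LL_j$.

Let $s$ be the slope of $b$. Fix a slope $\theta_+$ strictly between the slopes of $\LL_1$ and those of $\LL_2$, and a slope $\theta_-$ strictly between those of $\LL_{-2}$ and $\LL_{-1}$. Put
\[
\alpha=\theta_+-s>0,\qquad \beta=s-\theta_->0 .
\]

For a point $p$, let $h_j(p)$ be the number of lines of $\LL_j$ strictly below $p$. These are our rank potentials, and they have two evident monotonicity properties.
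\begin{enumerate}[(R1)]
\item Every $h_j$ is non-decreasing along a vertical line, going up.
\item As $p$ moves to the right along a line of $\LL_i$, where $i\ne j$, the rank $h_j(p)$ changes by one at each crossing with $\LL_j$, and nowhere else. It increases if $j<i$ and decreases if $j>i$.
\end{enumerate}

For $t\in\Z$, let $X(t)$ be the abscissa of the vertex of $S^t\omega$. These abscissae increase with $t$ and all lie in the epoch. For $j\neq0$, let $r_j$ be the frequency of crossings with $\LL_j$ along $b$. Since $\ell_j$ crosses $b$ in the epoch, Theorem~\ref{thm:birkhoff} gives $r_j>0$. All constants and asymptotic notation in Lemmas~\ref{lem:companion} and~\ref{lem:growth} may depend on $\omega$.

We first find lines that stay close to $b$ over a long distance. Lines are identified with affine functions.

\begin{lemma}\label{lem:companion}
There is an integer $K\ge1$ such that the following holds for every integer $R\ge1$ and all sufficiently large integers $m$.
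\begin{enumerate}[(i)]
\item There is a line $b'$ such that the gap $g=b'-b$ satisfies, for all integers $|t|\le Rm$,
\[
X(t)-X(t-m)\le \frac{g(X(t))}{\alpha}\le X(t)-X(t-Km),\qquad
\frac{g(X(t))}{\beta}\le X(t+Km)-X(t).
\]
\item There is a line $b'$ such that the gap $g=b'-b$ satisfies, for all integers $|t|\le Rm$,
\[
X(t+m)-X(t)\le \frac{g(X(t))}{\beta}\le X(t+Km)-X(t),\qquad
\frac{g(X(t))}{\alpha}\le X(t)-X(t-Km).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The two statements are exchanged by a reflection in the $y$-axis, and both remain true when $K$ is increased. It therefore suffices to prove (i).

Put $c=\ell_3$. Since $\ell_2$ crosses $c$ in the epoch, the frequency $r'$ of crossings with $\LL_2$ along $c$ is positive. Define
\[
r=\min_{j\ne0} r_j,\qquad A=\lceil 6r_2/r'\rceil,\qquad B=\lceil 2A/r\rceil,\qquad K=3B+3 .
\]
None of these numbers depends on $R$.

\emph{Choosing $b'$.} Fix a positive rational $\eta\le r/(32(R+B))$, and rationals $\tilde r_j$ with $|\tilde r_j-r_j|<\eta$. Given an integer $C$, call a flag \emph{regular} if its line is in $\LL_0$ and, for every $j\neq0$, every $k\ge0$ and both directions, the number of crossings with $\LL_j$ among the next $k$ vertices of this line is within $\eta k+C$ of $\tilde r_jk$. That number is then within $2\eta k+C$ of $r_jk$. Choose $C$ so that the flag $(b\cap c,b)$ is regular.

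The map $\sigma S\sigma$ moves this flag along $c$, through the successive lines that cross $c$. By Theorem~\ref{thm:birkhoff}, regular flags occur among them with positive frequency. Hence, for all large $m$, there is a regular flag $(z,b')$ such that $z$ is the $k$-th vertex of $c$ to the right of $b\cap c$, with $Am\le k\le 2Am$. As $c$ is a path line, $z$ is in the epoch.

For $j\in\{-1,1,2,4\}$ put $H_j=(h_j(z)-h_j(b\cap c))/r_j$. For large $m$, at least $r'k/2$ of these $k$ vertices are crossings with $\LL_2$. Since $c\in\LL_3$, property (R2) gives
\begin{equation}\label{eq:H}
H_{-1}\ge0,\qquad H_2\ge3m,\qquad H_4\le0,\qquad |H_j|\le Bm .
\end{equation}

\emph{Counting the lines between $b$ and $b'$.} Fix $|t|\le Rm$. Let $p\in b$ and $p'\in b'$ be the points with abscissa $\xi=X(t)$, and put
\[
d_j=\frac{h_j(p')-h_j(p)}{r_j},\qquad j\in\{-1,1,2,4\}.
\]
Let $u$ be the number of vertices of $b'$ between $z$ and $p'$, with a minus sign if $p'$ is to the left of $z$. It is finite, because $x(z)$ and $\xi$ are both in the epoch. Evaluate $h_j(p')-h_j(p)$ by walking from $p$ to $b\cap c$, then to $z$, and then to $p'$. By (R2) and regularity,
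\begin{equation}\label{eq:d}
\bigl|\,d_j-H_j+\sgn(j)\,(u-t)\,\bigr|\le e,\qquad\text{where } e=\frac{2\eta}{r}\bigl(|t|+|u|\bigr)+O(1),
\end{equation}
and the $O(1)$ term depends on neither $m$ nor $t$.

By (R1), the $d_j$ are all non-negative if $g(\xi)\ge0$, and all non-positive if $g(\xi)\le0$. In particular $|d_1-d_{-1}|\le|d_1+d_{-1}|$, which by \eqref{eq:H} and \eqref{eq:d} gives $|u-t|\le2Bm+2e$. Substituting this into the definition of $e$, we get
\[
e\le\frac{2\eta}{r}(2Rm+2Bm+2e)+O(1)\le\frac m8+\frac e8+O(1).
\]
Thus $e\le m/2$ for large $m$, and $|d_j|\le(3B+2)m$ for all four values of $j$.

Next, $d_2+d_{-1}\ge H_2+H_{-1}-2e>0$. Hence $g(\xi)>0$, and all the $d_j$ are non-negative. It follows that $d_2\ge d_2-d_4\ge H_2-H_4-2e\ge2m$. To summarize,
\begin{equation}\label{eq:counts}
d_2\ge2m,\qquad d_1\le(K-1)m,\qquad d_{-1}\le(K-1)m .
\end{equation}
Note that $r_jd_j$ is the number of lines of $\LL_j$ that meet the half-open vertical segment $[p,p')$.

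\emph{From counts to lengths.} The lines through $p'$ with slopes $\theta_+$ and $\theta_-$ meet $b$ at the abscissae
\[
\xi^-=\xi-g(\xi)/\alpha\qquad\text{and}\qquad \xi^+=\xi+g(\xi)/\beta .
\]
For $t_1\le t_2$ in $[-(R+K)m,(R+K)m]$, the number of lines of $\LL_j$ that cross $b$ in $[X(t_1),X(t_2)]$ is $r_j(t_2-t_1)+o(m)$, uniformly in $t_1$ and $t_2$. We compare this with \eqref{eq:counts}.

A line of $\LL_2$ has slope greater than $\theta_+$. If it meets $[p,p')$, it crosses $b$ in $[\xi^-,\xi]$. This interval thus contains at least $2r_2m$ crossings with $\LL_2$, and so $\xi^-<X(t-m)$.

A line of $\LL_1$ has slope between $s$ and $\theta_+$. If it crosses $b$ in $[\xi^-,\xi]$, it meets $[p,p')$. This interval thus contains at most $(K-1)r_1m$ crossings with $\LL_1$, and so $\xi^->X(t-Km)$.

In the same way, a line of $\LL_{-1}$ that crosses $b$ in $[\xi,\xi^+]$ meets $[p,p')$, and so $\xi^+<X(t+Km)$. These are the three inequalities in (i).
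\end{proof}

We now use the fact that the gap is an affine function. Put $w(M)=X(M)-X(-M)$.

\begin{lemma}\label{lem:growth}
There is an integer $m_0\ge1$ such that $w(M)\le O(M^{3/2})\cdot w(m_0)$ for all integers $M\ge m_0$.
\end{lemma}
\begin{proof}
Put $Q=16K^2$ and $\rho_0=2^{1/(QK)}$. Choose an integer $N>K^2$ with
\begin{equation}\label{eq:N}
\rho_0^{\,N-K^2}>1+\frac1{1-1/\rho_0},
\end{equation}
and put $R=\max\{QK,NK^2\}$. For large $m$, take the gap $g$ of Lemma~\ref{lem:companion}(i), and let $y(t)=g(X(t))/\alpha$. For $|t|\le Rm$ we have
\begin{equation}\label{eq:y}
0<X(t)-X(t-m)\le y(t)\le X(t)-X(t-Km).
\end{equation}

Let $q\neq0$ be the slope of $g/\alpha$, so that $y(t)-y(t')=q\,(X(t)-X(t'))$. Multiplying \eqref{eq:y} by $q$ gives
\begin{align*}
y(t-Km)&\le(1-q)\,y(t)\le y(t-m) &&\text{if } q>0,\\
y(t-m)&\le(1-q)\,y(t)\le y(t-Km) &&\text{if } q<0.
\end{align*}
Since $y(-Km)>0$, we have $q<1$. Let $\rho>1$ be the larger of $1-q$ and $1/(1-q)$. Then, on the range $|t|\le Rm$, the sequence $y$ is positive and monotone, it changes by a factor of at most $\rho$ over any $m$ steps, and it changes by a factor of at least $\rho$ over any $Km$ steps.

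We claim that $\rho\le\rho_0$. Suppose not, and assume first that $y$ is increasing. We estimate the ratio $\alpha/\beta$ in two ways. Lemma~\ref{lem:companion}(i), applied with $Km$ in place of $m$ and with $t=0$, gives
\[
\frac\alpha\beta\le\frac{X(K^2m)-X(0)}{X(0)-X(-Km)}
=\frac{y(K^2m)-y(0)}{y(0)-y(-Km)}\le\frac{\rho^{K^2}}{1-1/\rho}.
\]
Lemma~\ref{lem:companion}(ii), applied with $NKm$ in place of $m$ and with $t=0$, gives
\[
\frac\alpha\beta\ge\frac{X(NKm)-X(0)}{X(0)-X(-NK^2m)}
=\frac{y(NKm)-y(0)}{y(0)-y(-NK^2m)}\ge\rho^N-1.
\]
Together these yield $\rho^{N-K^2}\le1+1/(1-1/\rho)$, which contradicts \eqref{eq:N}. If $y$ is decreasing, exchanging the roles of (i) and (ii) gives the same two estimates for $\beta/\alpha$. This proves the claim.

It follows that $y(t)\le2y(0)$ for $|t|\le QKm$. Cut this range into $2QK$ pieces of $m$ steps each, and apply \eqref{eq:y} to each piece and then at $t=0$. We obtain
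\[
w(QKm)\le4QK\,y(0)\le4QK\,w(Km)=Q^{3/2}\,w(Km).
\]
This holds for all large $m$. Let $m_0$ be a large multiple of $K$. Iteration gives $w(Q^im_0)\le Q^{3i/2}w(m_0)$ for all $i\ge0$, and the lemma follows because $w$ is increasing.
\end{proof}

Such slow growth cannot be typical, as the following elementary count shows.

\begin{lemma}\label{lem:count}
Let $N>L\ge1$ be integers and let $x_1<x_2<\cdots$ be real numbers. Among any $N-L$ consecutive indices $i$ for which $x_{i\pm N}$ are defined, at most $2LN^{4/5}$ satisfy
\begin{equation}\label{eq:slow}
x_{i+N}-x_{i-N}\le N^{4/5}\,(x_{i+L}-x_{i-L}).
\end{equation}
\end{lemma}
\begin{proof}
Let the indices run from $i_1$ to $i_2$, and put $D=x_{i_2+L}-x_{i_1-L}$. For each of them the left side of \eqref{eq:slow} is at least $D$. The differences $x_{i+L}-x_{i-L}$ add up to at most $2LD$, so at most $2LN^{4/5}$ of them can be $D/N^{4/5}$ or more.
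\end{proof}

\begin{theorem}\label{thm:lines}
Every monotone path in an arrangement of $n$ lines has $o(n^2)$ turns.
\end{theorem}
\begin{proof}
Suppose not, and pass to the limit of Section~\ref{properties}. Let $\omega=(v,b)$ be a generic flag at a turn, with $x(v)=x_i$.

Between $X(0)$ and $X(M)$, the line $b$ is crossed by $(r_1+o(1))M$ lines of $\LL_1$ and by $(r_{-1}+o(1))M$ lines of $\LL_{-1}$. By Lemma~\ref{lem:triangle}, each of the former crosses each of the latter within this range. The range thus contains $\Omega(M^2)$ vertices, and the same is true between $X(-M)$ and $X(0)$. Hence, for every large $N$, there is an $M=O(\sqrt N)$ with $x_{i+N}-x_{i-N}\le w(M)$.

Since $X(\pm m_0)$ lie in the epoch, there is also an integer $L$ with $w(m_0)\le x_{i+L}-x_{i-L}$. Lemma~\ref{lem:growth} now gives
\[
x_{i+N}-x_{i-N}\le O(N^{3/4})\,(x_{i+L}-x_{i-L}).
\]
So every generic flag at a turn satisfies \eqref{eq:slow} for some $L$ and all sufficiently large $N$.

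For fixed $L$ and $N$, the flags that satisfy \eqref{eq:slow} form an internal set. By Lemma~\ref{lem:count}, its measure is at most $2LN^{4/5}/(N-L)$, which tends to $0$ as $N\to\infty$. Therefore, for fixed $L$ and $N_0$, the flags that satisfy \eqref{eq:slow} for all $N\ge N_0$ form a null set. Countably many such sets cover the generic flags at turns. But these flags have measure at least $2\varepsilon$, a contradiction.
\end{proof}

\section{Monotone paths in pseudoline arrangements}

We now turn to the lower bound for pseudolines. We outline the construction first, and then give the details of one round.

\subsection{The high-level construction}
We start with $2^k$ horizontal and $2^k$ vertical lines, and put a short walk with one turn at each of the $4^k$ crossings. We then join the walks in $k$ rounds.

A round groups the walks into $6\times6$ blocks, and joins the walks of each block into one, using a constant number of new curves. These curves are shared by all the blocks on a line of direction $(2,-1)$ or $(-1,1)$. The two directions form a basis of the integer lattice, and we make them the coordinate directions of the next round. Grouping divides the side of the grid by $6$, and the change of coordinates multiplies it by at most $3$. Each round therefore halves the grid, and the total number of curves is $O(2^k)$.

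\subsection{Configurations}
In this section a \emph{curve} is a simple oriented polygonal curve with finitely many edges, of which the first and the last are rays. A \emph{walk} is a bounded path that follows curves in their direction, and may turn from one curve onto another at a crossing.

A \emph{$p$-configuration} consists of a finite set of curves, a finite set of walks, and $p^2$ rectangles called \emph{nodes}. The nodes are the products of $p$ disjoint compact intervals on the $x$-axis with $p$ disjoint compact intervals on the $y$-axis. We require the following.
\begin{enumerate}[(C1)]
\item Two curves have at most one common point, and they cross there. No point lies on three curves.
\item Outside the nodes, both coordinates are non-decreasing along every curve.
\item Every walk lies in a node, and no node contains two walks.
\end{enumerate}
These conditions are preserved when we enlarge the grid by empty nodes. They are also preserved by any map $(x,y)\mapsto(\varphi(x),\psi(y))$, where $\varphi$ and $\psi$ are increasing piecewise linear bijections of $\R$ with finitely many pieces.

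\subsection{Halving the grid}

\begin{lemma}\label{lem:round}
Every $2p$-configuration can be turned into a $p$-configuration, by adding $70p$ curves and without decreasing the total number of turns of its walks.
\end{lemma}
\begin{proof}
Put $q=\lceil p/3\rceil$ and $W=10^4$. Add empty nodes to get a grid of side $6q$. Apply a map as above so that the nodes become squares of side $1/100$ centered at the points
\[
(WI+i,\;WJ+j),\qquad 0\le I,J<q,\quad 0\le i,j\le5 .
\]
The $36$ nodes with given $I$ and $J$ form a \emph{block}.

A \emph{site} is a point $(WI,WJ)$, where $I$ and $J$ are integers with $0\le I+J<p$ and $0\le I+2J<p$. Since $3q-3<p$, every block is located at a site. For $0\le s<p$, the lines $x+2y=Ws$ are the \emph{$U$-axes} and the lines $x+y=Ws$ are the \emph{$D$-axes}. Each $U$-axis meets each $D$-axis at a site, and every site arises in this way. The \emph{box} of a site is the square of side $600$ centered there. \emph{Local coordinates} have their origin at a site.

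\emph{The new curves.} Along each $U$-axis we add curves $U_0,\ldots,U_{34}$, and along each $D$-axis we add curves $D_0,\ldots,D_{34}$. This makes $70p$ curves. Each is the graph of a function. The curves $U_h$ and $D_h$ coincide with their axis translated upwards by $h$, except within horizontal distance $200$ of a site on the axis. In local coordinates at such a site they are given by
\[
\begin{array}{lll}
U_h(x)=\tfrac16\bigl(h+\tfrac13-x\bigr), & D_h(x)=\tfrac16\bigl(h+\tfrac23-x\bigr) & \text{for } |x|\le100,\\[4pt]
U_h(x)=h-x/2, & D_h(x)=h-x & \text{for } |x|=200,
\end{array}
\]
and by linear interpolation for $100\le|x|\le200$. We orient the curves $U_h$ to the right and the curves $D_h$ to the left.

All these functions are strictly decreasing. Each curve stays within vertical distance $100$ of its axis, and its modified parts lie in boxes. In local coordinates, the nodes of a block are centered on the lines $x+6y=0,1,\ldots,35$, one on each. The new curves pass through the block on the lines $x+6y=h+\frac13$ and $x+6y=h+\frac23$. Hence they avoid all nodes.

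\emph{Condition (C1).} An old curve can meet a new one only outside the nodes. There it passes from below the decreasing graph to above it, by (C2). Since it can never pass back, the two curves meet at most once.

Two $U$-curves are disjoint. If they have the same axis, this is because they keep their vertical order, and otherwise it is because their axes are far apart. The same holds for two $D$-curves.

Finally, consider curves $U_h$ and $D_l$ in local coordinates at the site where their axes meet. The difference $U_h-D_l$ is negative for $x\le-200$ and positive for $x\ge200$. It equals the non-zero constant $(h-l-\frac13)/6$ for $|x|\le100$, and it is linear on the two remaining intervals. So it has exactly one zero, where it changes sign. For $l=h$, this zero lies in the interval $100<x<200$.

Tiny generic vertical translations of the new curves remove all triple points, and affect nothing else in the proof.

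\emph{Joining the walks.} Consider one block, in local coordinates, and order its walks by the value of $x+6y$ at the centers of their nodes. Let $P$ and $P'$ be consecutive walks, and let $h$ be the value for $P$. Thus $P$ lies below the line $x+6y=h+\frac13$, and $P'$ lies above the line $x+6y=h+\frac23$.

Extend $P$ forwards along its last curve. It starts in the triangle
\[
x\ge-1,\qquad y\ge-1,\qquad x+6y\le h+\tfrac13 ,
\]
and must eventually leave it. By (C2), it cannot reach either of the two axis-parallel sides. So it leaves through the third side, which is a part of $U_h$ with $|x|<100$. Similarly, extend $P'$ backwards along its first curve. It leaves the triangle $x\le6$, $y\le6$, $x+6y\ge h+\frac23$ at a point of $D_h$ with $|x|<100$.

We join the two extended walks as follows. At the end of the first, turn onto $U_h$ and follow it to the right until it crosses $D_h$. Turn onto $D_h$ and follow it to the left until the beginning of the second. All curves are followed in their direction, and we stay in the box. Doing this for all consecutive pairs merges the walks of the block into a single walk, which lies in the box and retains all their turns.

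\emph{The new coordinates.} Put $x'=x+y$ and $y'=x+2y$. Outside the boxes, the $U$-curves have direction $(2,-1)$ and the $D$-curves have direction $(-1,1)$. These become $(1,0)$ and $(0,1)$. Both new coordinates are also non-decreasing along the old curves outside the boxes, since the boxes contain all the old nodes.

The sites become the points $(Ws',Ws)$ with $0\le s',s<p$. Take as the new nodes the axis-parallel squares of side $1800$ centered at these points. They are disjoint, and each contains the image of the corresponding box. Hence (C2) and (C3) hold.
\end{proof}

\subsection{The size of the construction}
It remains to count the curves and to make them $x$-monotone. We use the sweeping theorem for pseudolines~\cite{FW,Goo}, in the following form. Suppose that finitely many simple curves run across a strip, each oriented from the first boundary line to the second, that every two meet exactly once and cross there, and that no three are concurrent. Then there is an arrangement of $x$-monotone pseudolines in which each pseudoline, from left to right, meets the others in the same order as the corresponding oriented curve.

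\begin{theorem}\label{thm:pseudo}
For every $n\ge72$ there is an arrangement of $n$ pseudolines with a monotone path that has at least $(n/144)^2$ turns. Consequently, $\lambda^*(n)=\Theta(n^2)$.
\end{theorem}
\begin{proof}
Choose $k\ge0$ with $72\cdot2^k\le n<144\cdot2^k$. Take $2^k$ horizontal lines oriented to the right and $2^k$ vertical lines oriented upwards. Put a small square node around each crossing, and in it a walk that turns at the crossing. This is a $2^k$-configuration with $4^k$ turns.

Applying Lemma~\ref{lem:round} $k$ times gives a $1$-configuration. It has a single walk, with at least $4^k$ turns, and its number of curves is
\[
2\cdot2^k+70\,(2^{k-1}+\cdots+2+1)<72\cdot2^k\le n .
\]

Take a strip $|x+y|\le C$ whose interior contains the node and all crossings and bends. By (C2), every curve enters the strip once, through the line $x+y=-C$, and leaves it once, through the line $x+y=C$. Add curves that run across the strip without meeting any others, until there are $n$ in total.

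By (C1), two curves leave the strip in the opposite order to that in which they entered if and only if they have crossed. Widen the strip, and continue the curves by repeatedly swapping two neighbors that have not yet crossed. When no such neighbors remain, the initial order has been reversed, so every pair has crossed exactly once.

The sweeping theorem now gives an arrangement of $n$ pseudolines with the same order of crossings along every curve. Our walk follows the curves in their direction, so it becomes a monotone path in this arrangement. It has at least $4^k>(n/144)^2$ turns.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BRSSS} J.~Balogh, O.~Regev, C.~Smyth, W.~Steiger and M.~Szegedy, Long monotone paths in line arrangements, \emph{Discrete Comput. Geom.} 32 (2004), 167--176.
\bibitem{BHJKRST} R.~Ben-Avraham, M.~Henze, R.~Jaume, B.~Keszegh, O.~E.~Raz, M.~Sharir and I.~Tubis, Partial-matching and Hausdorff RMS distance under translation: Combinatorics and algorithms, arXiv:1411.7273, 2014.
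\bibitem{BMP} P.~Brass, W.~Moser and J.~Pach, \emph{Research Problems in Discrete Geometry}, Springer, 2005.
\bibitem{Dum} A.~Dumitrescu, Monotone paths in line arrangements with a small number of directions, \emph{Discrete Comput. Geom.} 33 (2005), 687--697.
\bibitem{EG} H.~Edelsbrunner and L.~J.~Guibas, Topologically sweeping an arrangement, \emph{J. Comput. System Sci.} 38 (1989), 165--194.
\bibitem{ES} G.~Elek and B.~Szegedy, A measure-theoretic approach to the theory of dense hypergraphs, \emph{Adv. Math.} 231 (2012), 1731--1772.
\bibitem{FW} S.~Felsner and H.~Weil, Sweeps, arrangements and signotopes, \emph{Discrete Appl. Math.} 109 (2001), 67--94.
\bibitem{Goo} J.~E.~Goodman, Proof of a conjecture of Burr, Gr\"unbaum, and Sloane, \emph{Discrete Math.} 32 (1980), 27--35.
\bibitem{Loeb} P.~A.~Loeb, Conversion from nonstandard to standard measure spaces and applications in probability theory, \emph{Trans. Amer. Math. Soc.} 211 (1975), 113--122.
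\bibitem{Mat} J.~Matou\v sek, Lower bounds on the length of monotone paths in arrangements, \emph{Discrete Comput. Geom.} 6 (1991), 129--134.
\bibitem{RT} R.~Radoi\v ci\'c and G.~T\'oth, Monotone paths in line arrangements, \emph{Comput. Geom.} 24 (2003), 129--134.
\bibitem{Rote} G.~Rote, Partial least-squares point matching under translations, \emph{Proc. 26th European Workshop on Computational Geometry}, 2010, 249--251.
\bibitem{Wal} P.~Walters, \emph{An Introduction to Ergodic Theory}, Springer, 1982.
\end{thebibliography}

\end{document}
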